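\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ba}{\mathbf{a}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Fourier Coefficients and Mesoscopic Peaks of $|\zeta|^2$]{On the Fourier Coefficients and Mesoscopic Peaks of $|\zeta|^2$ on the Critical Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two unconditional limit theorems for $|\zeta(1/2+i\tau+ih)|^2$, where $h\in[0,1]$ and $\tau$ is uniform on $[T,2T]$. They hold in a range of frequencies $\xi$ that includes $(\log T)^\alpha$ for every $0<\alpha<1$. Let $\sigma^2=\pi^{-1}(1/\log\xi-1/\log\log T)$. The Fourier coefficient at $\xi$, divided by $\sigma$ times the total mass, converges to an isotropic Cauchy variable. With the same normalization, the largest mass of a window of length $1/\xi$ converges to a Fr\'echet variable. The second result gives a randomly shifted Gumbel law, of the kind predicted by Fyodorov, Hiary and Keating, for the local mean square of $\zeta$ on the critical line.
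\end{abstract}

\maketitle

\section{Introduction}

If $X_t$ is a regularization, of variance $t$, of a logarithmically correlated Gaussian field on $[0,1]$, then the measures $\sqrt t\,e^{\sqrt2X_t(h)-t}\dd h$ converge to \emph{critical Gaussian multiplicative chaos} (GMC) \cite{DRSV}. One reason to study this measure is that it should describe the Riemann zeta function in typical short intervals \cite{FHK,FK,SW}. Let $\tau$ be uniform on $[T,2T]$, and put
\[
 t=\log\log T,\qquad Z_T(h)=\frac{|\zeta(1/2+i\tau+ih)|^2}{\log T},\qquad \mu_T(\mathrm{d}h)=\sqrt t\,Z_T(h)\dd h .
\]

The link between the two is the random Euler product. Let $f$ be a Steinhaus function: $f$ is completely multiplicative, and the $f(p)$ are independent and uniform on the unit circle. Set
\[
 F_P(h)=\prod_{p\le P}\Big(1-\frac{f(p)}{p^{1/2+ih}}\Big)^{-1},\qquad \Pi_P=\prod_{p\le P}\Big(1-\frac1p\Big)^{-1},\qquad w_P=\frac{|F_P|^2}{\Pi_P}.
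\]
Saksman and Webb \cite[Theorem 1.9]{SW} showed that $\sqrt{\log\log P}\,w_P(h)\dd h$ converges in law to a critical GMC multiplied by a positive continuous random function. We use only the consequence that
\begin{equation}\label{eq:SW}
 \sqrt{\log\log P}\int_0^1w_P(h)\dd h\xrightarrow{\ d\ }\M\quad(P\to\infty),\qquad 0<\M<\infty\ \text{ a.s.}
\end{equation}
This paper concerns the structure of $\mu_T$ at frequencies which grow with $T$.

\subsection{Earlier work}
Garban and Vargas \cite{GV} asked whether the Fourier coefficients $c_n$ of critical GMC tend to zero. Arguin and Hamdan \cite{AH} obtained decay in probability at rate $(\log n)^{-1/4+\varepsilon}$. Cai, Chen, Fang and Guo \cite{CCFG1} proved almost sure decay. Wong \cite{Wong} showed that $\sqrt{\log n}\,c_n$ is tight and found the limit law of power sums of the masses of small cells. Finally, \cite{CCFG2} identified the limit of $\sqrt{\pi\log n}\,c_n/c_0$ as an isotropic Cauchy variable. All these results concern the limiting Gaussian measure.

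For $\zeta$ itself, Harper \cite{HarperP} proved that the total mass of $\mu_T$ is tight; see \cite{AH2} for mesoscopic intervals. Fyodorov, Hiary and Keating \cite{FHK,FK} conjectured that the recentered maximum of $\log|\zeta(1/2+i\tau+ih)|$ converges to a randomly shifted Gumbel variable. Arguin, Bourgade and Radziwi\l\l\ \cite{ABR} proved tightness. Ouimet \cite{Ouimet} recently obtained a limit law for the maximum on expanding intervals near the critical line, where there is no random shift.

\subsection{Main results}
Let $\xi=\xi(T)$ be deterministic, with
\begin{equation}\label{eq:range}
 (\log t)^{20}\le\log\xi\le t-(\log t)^{20}.
\end{equation}
Thus $\xi$ runs from $(\log T)^{o(1)}$ to $(\log T)^{1-o(1)}$. Define
\[
 c_T(\xi)=\int_0^1e^{i\xi h}\mu_T(\mathrm{d}h),\qquad
 \sigma=\sqrt{\frac1\pi\Big(\frac1{\log\xi}-\frac1{\log\log T}\Big)}.
\]
Let $\mathcal C$ be independent of $\M$, with $\E e^{i\Re(\bar z\mathcal C)}=e^{-|z|}$ for $z\in\mathbb C$.

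\begin{theorem}\label{thm:cauchy}
Under \eqref{eq:range}, as $T\to\infty$,
\[
 \big(c_T(0),\,\sigma^{-1}c_T(\xi)\big)\xrightarrow{\ d\ }(\M,\M\,\mathcal C).
\]
In particular, $\PP\big(|c_T(\xi)|>x\sigma c_T(0)\big)\to(1+x^2)^{-1/2}$ for every $x\ge0$.
\end{theorem}

When $\log\xi=o(t)$, this agrees with the Gaussian result of \cite{CCFG2}. At $\xi=(\log T)^\alpha$, the coefficients of $|\zeta|^2$ are smaller than those of the limiting chaos by the factor $\sqrt{1-\alpha}$.

The Cauchy law is produced by a few narrow peaks. Our second theorem describes the largest one. Put
\[
 \mathfrak m_T(\xi)=\max_{0\le a\le1-1/\xi}\mu_T\big([a,a+1/\xi]\big).
\]

\begin{theorem}\label{thm:max}
Under \eqref{eq:range}, $(c_T(0),\sigma^{-1}\mathfrak m_T(\xi))$ converges in law to $(\M,\M e^{\mathcal G})$, where $\mathcal G$ is a standard Gumbel variable independent of $\M$. In particular, if $\xi=(\log T)^\alpha$ with $0<\alpha<1$, then
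\begin{multline*}
 \max_{0\le a\le1-1/\xi}\log\Big(\xi\int_a^{a+1/\xi}|\zeta(\tfrac12+i\tau+ih)|^2\dd h\Big)-(1+\alpha)t+\log t\\
 \xrightarrow{\ d\ }\mathcal G+\log\M+\tfrac12\log\tfrac{1-\alpha}{\pi\alpha}.
\end{multline*}
\end{theorem}

The correction $-\log t$ differs from the correction $-\frac32\log t$ in the pointwise maximum of $\log|\zeta|^2$. Neither theorem assumes anything about the zeros of $\zeta$.

Both theorems contain the convergence $c_T(0)\to\M$. Convergence of $\mu_T$ against fixed test functions was conjectured in \cite{SW}, and we understand that a proof has been announced by Harper, Saksman and Webb. We claim no novelty for that part. It does not determine the statistics above, which are $o(1)$ before they are divided by $\sigma$.

\subsection{Proof elements}
We compare $Z_T$ with a Gaussian model up to an error $t^{-3/2+o(1)}$, against arbitrary bounded test functions that may depend on $T$. For comparison, $\int Z_T$ has order $t^{-1/2}$, and our statistics have order $t^{-1}$ when $\xi=(\log T)^\alpha$.

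This precision forces us to keep all primes up to $T^{o(1)}$, with a slowly decaying exponent. The obstacle is that the $p^{-i\tau}$ imitate independent variables only inside Dirichlet polynomials of limited length, whereas our limit laws have no finite mean. We overcome it as follows. For a statistic $\mathcal F$, consider a regularized version $\Delta$ of $1+i\mathcal F$. In the Steinhaus model, $1/\Delta$ is smooth enough to be very close to a short polynomial $Q$. Up to a tiny error, $\E|Q\Delta-1|^2$ is the mean value of a short polynomial, so it remains small when $f(n)=n^{-i\tau}$. Hence $Q$ approximates $1/\Delta$ under both laws, and the two Stieltjes transforms of $\mathcal F$ agree asymptotically. This is in the spirit of Braverman's proof that limited independence fools small circuits \cite{Braverman}. The remaining primes are removed by a conditional variance estimate; conditioning on small primes in this way goes back to Harper \cite{HarperR,HarperC}.

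In the Gaussian model we prove a Poisson limit for the masses of small cells at a finite cutoff. Poisson approximation of cell masses and averaging of phases appear, for the limiting measure, in \cite{Wong,CCFG2}. The same mechanism gives the $1$-stable fluctuations found by Maillard and Pain \cite{MP}. We also use the buffer zones of \cite{MRV}, the late barrier of \cite{BM}, and a block coupling modelled on that of \cite{SW}.

\subsection{A conjecture for the remaining frequencies}
Our proof stops short of the scale $1/\log T$, and it gives no limit law for the pointwise maximum. We expect the margins in \eqref{eq:range} to be unnecessary.

\begin{conj}
Both theorems hold whenever $\xi\to\infty$ and $\xi=o(\log T)$.
\end{conj}

\subsection{Organisation and notation}
Section \ref{sec:prelim} collects Gaussian estimates. Section \ref{sec:main} deduces the theorems from three propositions, which are proved in Sections \ref{sec:poisson}--\ref{sec:arith}. Throughout,
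\begin{gather*}
 g=(\log t)^2,\qquad L=\log\xi,\qquad r_0=g^3+g,\qquad N=t-2g,\qquad \log\log P=t-g,\\
 \kappa=\frac{\sigma}{\sqrt t}=\frac1t\sqrt{\frac{t-L}{\pi L}},\qquad \beta=g^3t^{-3/2}.
\end{gather*}
By \eqref{eq:range}, $\min(L,t-L)\ge g^{10}$ and $\beta=o(\kappa)$. The symbols $O_\PP$ and $o_\PP$ denote bounds in probability. A quantity is \emph{negligible} if it is $O_\PP(t^{-A})$ for every $A$; an example is $t^Ce^{-cg}$. Integrals without limits are over $h\in[0,1]$.

\section{Preliminary estimates}\label{sec:prelim}

\subsection{The Gaussian model}
Fix a smooth, even, positive definite function $k$, supported in $[-1,1]$, with $k(0)=1$. Let $X$ be the $\star$-scale invariant field with
\[
 \E[X_s(h)X_{s'}(h')]=\int_0^{s\wedge s'}k(e^a(h-h'))\dd a .
\]
Its increments after time $s$ are independent on sets at distance at least $e^{-s}$. The field $(X_{s+n}-X_s)(h)$ has the law of $X_n(e^sh)$.

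Let $W_{r_0}$ be a positive random $C^1$ function on $[0,1]$, independent of $X$, such that
\begin{equation}\label{eq:H}
 \E W_{r_0}(h)=1,\qquad \int W_{r_0}=o_\PP(1/g),\qquad \PP\big(\|(\log W_{r_0})'\|_\infty>te^{r_0}\big)\to0 .
\end{equation}
For $r_0\le s\le N$, define
\[
 W_s=W_{r_0}e^{\sqrt2(X_s-X_{r_0})-(s-r_0)},\qquad Y_s=s-\log W_s,\qquad D=\int(Y_{r_0})_+W_{r_0}.
\]
Write $\E_s$ for conditional expectation given the process up to time $s$. We also use the standard process $W^\circ_s=e^{\sqrt2X_s-s}$, with $Y^\circ_s=s-\log W^\circ_s$, for $s\ge0$. By Girsanov's theorem, tilting by $W_{s'}(h)/W_s(h)$ makes $Y_\cdot(h)$ a driftless Brownian motion of variance $2$ per unit time on $[s,s']$. The same holds for $Y^\circ$.

\begin{lemma}\label{lem:barrier}
With probability tending to one, $|\partial_hY_s(h)|\le4te^s$ and $Y_s(h)>-g$ for all $s\in[r_0,N]$ and $h\in[0,1]$. Moreover, for $0\le y\le2t$,
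\[
 \PP\big(\exists s\le t,\ h\in[0,1]:\ Y^\circ_s(h)\le-y\big)\ll te^{-y}.
\]
\end{lemma}
\begin{proof}
The Gaussian process $e^{-s}\partial_hX_s(h)$ on $[0,t]\times[0,1]$ has bounded variance. Its increments have variance $\ll|s-s'|+e^{2t}|h-h'|^2$. By Dudley's bound and the Borell--TIS inequality, its modulus is at most $t$ outside an event of probability $O(e^{-ct^2})$. With \eqref{eq:H}, this gives the derivative bound.

Given that bound, $Y_s(h)\le-y$ forces $\int W_s\gg e^y/t$. Apply Doob's inequality to the martingale $\int W_s$. The argument for $W^\circ$ is identical.
\end{proof}

\begin{lemma}\label{lem:two}
For $r_0\le s\le s'\le N$, $b\in\mathbb R$ and $h'\in[0,1]$,
\[
 \int_{|h-h'|\le e^{-s}}\E_s\Big[W_{s'}(h)\1\Big\{\min_{a\in[s,s']}Y_a(h)>b\Big\}W_{s'}(h')\Big]\dd h\ll te^{-b}W_s(h').
\]
The same holds for $W^\circ$ when $0\le s\le s'\le t$.
\end{lemma}
\begin{proof}
Let $a=s'\wedge\log(1/|h-h'|)$. The increments at $h$ and $h'$ on $[a,s']$ are independent. The integrand is therefore at most $\E_s[W_a(h)\1\{Y_a(h)>b\}W_a(h')]\le e^{a-b}W_s(h')$. Now integrate in $h$.
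\end{proof}

\subsection{Brownian estimates}
The first estimate describes how the mass of $W_r$ is distributed among the values of $Y_r$.

\begin{lemma}\label{lem:lln}
Let $g^9\le r\le N$. Let $\varphi\ge0$ be deterministic and uniformly bounded, possibly depending on $T$. Put $K_i=\int_{-g}^\infty|y|^ie^{-y^2/(8r)}\varphi(y)\dd y$. Up to a negligible error,
\[
 \int\varphi(Y_r)W_r=\frac{D}{2\sqrt\pi\,r^{3/2}}\int_0^\infty ye^{-y^2/(4r)}\varphi(y)\dd y+\frac{1+D}{r^{3/2}}\big(O_\PP(g)K_0+o_\PP(1)K_1\big).
\]
\end{lemma}
\begin{proof}
For $b=\pm g$, let $H_b$ be the integral on the left, restricted to those $h$ with $Y_{r_0}(h)\le2r_0$ and $\min_{s\in[r_0,r]}Y_s(h)>b$. The first restriction has negligible cost, since $W_{r_0}\le e^{-r_0}$ wherever it fails. Up to this cost, Lemma \ref{lem:barrier} places the left side between $H_g$ and $H_{-g}$ with probability tending to one.

Let $q=r-r_0$. The transition density over time $q$ of the tilted process killed at $b$ is
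\[
 \frac{e^{-(x-y)^2/(4q)}}{\sqrt{4\pi q}}\big(1-e^{-(x-b)(y-b)/q}\big)
 =\frac{(x-b)(y-b)}{2\sqrt\pi\,r^{3/2}}\big(e^{-y^2/(4r)}+o(1)e^{-y^2/(8r)}\big).
\]
This is uniform for $b<x\le2r_0$ and $y>b$, because $r_0=o(\sqrt r)$. By \eqref{eq:H},
\[
 \int(Y_{r_0}-b)_+\1\{Y_{r_0}\le2r_0\}W_{r_0}=D+o_\PP(1).
\]
Hence $\E_{r_0}H_g$ and $\E_{r_0}H_{-g}$ both have the form claimed in the lemma. By the conditional Markov inequality, $H_{-g}-H_g\ge0$ is within the stated error. Finally, the finite range of dependence and Lemma \ref{lem:two} bound the conditional variance of $H_g$ by $O(te^{-g}\int W_{r_0})$, which is negligible.
\end{proof}

The choices $\varphi=1$ and $\varphi=\1_{(-\infty,Cg]}$, with $C$ fixed, give
\begin{gather}
 \sqrt t\int W_N=D/\sqrt\pi+(1+D)o_\PP(1),\label{eq:mass}\\
 \int\1\{Y_r\le Cg\}W_r=(1+D)\,O_\PP(g^2r^{-3/2}).\label{eq:low}
\end{gather}
The second estimate identifies the size-biased mass of an interval.

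\begin{lemma}\label{lem:bias}
Let $0<n\le t$, let $I\subset[0,1]$ be an interval with $|I|\ge e^{-3g}$, and put $V=\int_IW^\circ_n$. Let $\Lambda$ have the law of $\log V$ under $(V/|I|)\cdot\PP$. Let $M$ have density $(\pi n)^{-1/2}e^{-y^2/(4n)}$ on $(0,\infty)$. There is a coupling in which $\PP(|\Lambda-M|>5g)$ is negligible.
\end{lemma}
\begin{proof}
Work under $\hat\PP=|I|^{-1}W^\circ_n(h)\dd h\dd\PP$, with $h\in I$. Put $\Lambda=\log V$ and $M=-\min_{s\le n}Y^\circ_s(h)$. These have the required laws, and $\hat\PP(M>t)$ is negligible. For each integer $0\le y\le t+1$, Lemmas \ref{lem:two} and \ref{lem:barrier} give, respectively,
\begin{align*}
 \hat\PP(M<y,\ V>e^{y+g})&\le e^{-y-g}\,\hat\E[V\1\{M<y\}]\ll te^{-g},\\
 \hat\PP(M\ge y,\ V<|I|e^{y-g})&\le e^{y-g}\,\PP\big(\exists s\le n,\,h\in I:\ Y_s^\circ(h)\le-y\big)\ll te^{-g}.
\end{align*}
Sum over $y$, and use the values $y=\lfloor M\rfloor+1$ and $y=\lfloor M\rfloor$.
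\end{proof}

\section{Proof of the main theorems}\label{sec:main}

By a \emph{grid} we mean the collection of those intervals $I_j=[a+j\ell,a+(j+1)\ell)$ that lie in $[0,1]$. Here $a$ and $\ell$ are deterministic, and $\log(1/\ell)=L+O(g)$. For a density $u$, write $U_j(u)=\kappa^{-1}\int_{I_j}u$.

\begin{proposition}\label{prop:poisson}
Assume \eqref{eq:H} and that $D$ is tight, and fix a grid. Let $\Psi_j:[0,\infty)\to\mathbb C$ be uniformly Lipschitz, with $\Psi_j(0)=0$ and $|1-\Psi_j|\le1$. Suppose that they are periodic in $j$ with period $m\le2e^g$, and that
\[
 \frac1m\sum_{j=1}^m\Psi_j(x)=\Psi(x)+O(e^{-g}x),
\]
where $\Psi\not\equiv0$ is a fixed Lipschitz function with $0\le\Psi(x)\ll x^2\wedge1$. Put $\gamma=\int_0^\infty\Psi(x)x^{-2}\dd x$. Then
\[
 \E_{r_0}\prod_j\big(1-\Psi_j(U_j(W_N))\big)=e^{-\gamma D/\sqrt\pi}+o_\PP(1).
\]
\end{proposition}

A finite deterministic family $\ba=(a_j)$ of complex functions on $[0,1]$ is \emph{admissible} if $\sum_j|a_j|\le1$. It may depend on $T$. We write
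\[
 \|u\|_\ba=\Big(\sum_j\Big|\int a_ju\Big|^2\Big)^{1/2}\le\int|u| .
\]

\begin{proposition}\label{prop:euler}
One can couple $w_P$ with a process $W$ satisfying \eqref{eq:H}, in such a way that $D/\sqrt\pi\to\M$ in law and $\|w_P-W_N\|_\ba=o_\PP(\beta)$ for every admissible $\ba$. Moreover, for each fixed $C>0$,
\begin{equation}\label{eq:high}
 \int w_P\1\{w_P>e^{t-Cg}\}=o_\PP(\beta).
\end{equation}
\end{proposition}

A \emph{polynomial statistic} is a functional
\[
 \mathcal F(u)=\sum_{l=1}^K\int_{[0,1]^l}\phi_l(h_1,\dots,h_l)\,u(h_1)\cdots u(h_l)\dd h_1\cdots\mathrm{d}h_l .
\]
Here $K$ is fixed, and the kernels $\phi_l$ are real, deterministic and bounded by $t^{O(1)}$.

\begin{proposition}\label{prop:arith}
There is a density $\bar w$ on $[0,1]$, which is a function of $(f(p))_{p\le P}$, with the following properties.
\begin{enumerate}
 \item For Steinhaus $f$, the integral $\int|\bar w-w_P|$ is negligible.
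 \item If a polynomial statistic $\mathcal F(\bar w)$ converges in law for Steinhaus $f$, then it has the same limit for $f(n)=n^{-i\tau}$.
 \item For $f(n)=n^{-i\tau}$ and every admissible $\ba$, we have $\|Z_T-\bar w\|_\ba=o_\PP(\beta)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:cauchy} assuming the propositions]
Take $W$ from Proposition \ref{prop:euler}. Let $m=\lceil e^g\rceil$, and use the grid with $a=0$ and $\ell=2\pi/(m\xi)$. Then $\kappa^{-1}\int e^{i\xi h}W_N$ differs negligibly from $\sum_je^{2\pi ij/m}U_j(W_N)$.

For $z\ne0$, apply Proposition \ref{prop:poisson} with
\[
 \Psi_j(x)=1-e^{ix\Re(\bar ze^{2\pi ij/m})},\qquad \Psi(x)=\frac1{2\pi}\int_0^{2\pi}\big(1-\cos(x|z|\cos\theta)\big)\dd\theta .
\]
Since $\int_0^\infty(1-\cos cx)x^{-2}\dd x=\pi|c|/2$, we have $\gamma=|z|$. The variable $D$ is measurable at time $r_0$, so \eqref{eq:mass} gives
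\begin{equation}\label{eq:pair}
 \Big(\sqrt t\int u,\ \kappa^{-1}\int e^{i\xi h}u\Big)\xrightarrow{\ d\ }(\M,\M\,\mathcal C)
\end{equation}
for $u=W_N$.

Now $(\sqrt t+\kappa^{-1})\beta\to0$. By Propositions \ref{prop:euler} and \ref{prop:arith}(1), \eqref{eq:pair} holds for $u=\bar w$ with $f$ Steinhaus. By part (2) and the Cram\'er--Wold device, it holds for $u=\bar w$ with $f(n)=n^{-i\tau}$. By part (3), it holds for $u=Z_T$. This proves the theorem, as $\mathcal C$ has density $(2\pi)^{-1}(1+|z|^2)^{-3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max} assuming the propositions]
Fix a grid and an integer $K\ge2$. Let $\mathcal E_1<\mathcal E_2<\cdots$ be a unit rate Poisson process on $(0,\infty)$, independent of $\M$. Given $\M$, the points $\M/\mathcal E_l$ have intensity $\M x^{-2}\dd x$. Proposition \ref{prop:poisson}, with $\Psi_j(x)=1-e^{-\lambda x^K}$ for $\lambda>0$, therefore gives
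\[
 \Big(\sqrt t\int u,\ \|U(u)\|_{\ell^K}\Big)\xrightarrow{\ d\ }\Big(\M,\ \M\Big(\sum_l\mathcal E_l^{-K}\Big)^{1/K}\Big)
\]
for $u=W_N$. The sum $\sum_jU_j(u)^K$ is a polynomial statistic. Also $\|U(u)\|_{\ell^K}\le\kappa^{-1}\|u\|_\ba$ for $a_j=\1_{I_j}$. As in the previous proof, the limit therefore holds for $u=Z_T$.

For $U=U(Z_T)$, we have
\[
 1\ge\frac{\|U\|_{\ell^\infty}}{\|U\|_{\ell^K}}\ge\Big(\frac{\|U\|_{\ell^K}}{\|U\|_{\ell^2}}\Big)^{2/(K-2)} .
\]
The norm $\|U\|_{\ell^2}$ is tight, and the limit of $\|U\|_{\ell^K}$ is at least $\M/\mathcal E_1>0$. Letting $T\to\infty$ and then $K\to\infty$, we obtain
\begin{equation}\label{eq:gridmax}
 \big(c_T(0),\max_jU_j(Z_T)\big)\xrightarrow{\ d\ }(\M,\M/\mathcal E_1).
\end{equation}

With $\ell=1/\xi$, this maximum is a lower bound for $\mathfrak m_T(\xi)/\sigma$. For an upper bound, take $\ell=g/\xi$ and an independent offset $a$, uniform in $[0,\ell]$. The limit \eqref{eq:gridmax} persists, since it holds along every deterministic sequence of offsets. The leftmost maximizing window contains an endpoint of a cell with probability at most $1/g$. The incomplete cells at the ends of $[0,1]$ have negligible mass, because $\E Z_T(h)\ll1$.

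Thus, with probability tending to one, $\mathfrak m_T(\xi)/\sigma$ lies between two variables that have the same limit jointly with $c_T(0)$. It remains to put $\mathcal G=-\log\mathcal E_1$.
\end{proof}

\section{Proof of Proposition \ref{prop:poisson}}\label{sec:poisson}

Write $U_j=U_j(W_N)$, and put
\[
 r=\log(1/\ell)-2g,\qquad r'=r+3g,\qquad n=N-r .
\]
Then $r,n\gg g^{10}$ and $\kappa\sim\sqrt{n/(\pi r)}/N$. We work on the event $\|Y_r'\|_\infty\le4te^r$, which is measurable at time $r$ and has probability tending to one.

\subsection{Initial reductions}
The product is bounded, and it is Lipschitz in $(U_j)$ for the $\ell^1$ norm. We may therefore discard any set of $W_N$-mass $o_\PP(\kappa)$.

Group the cells into blocks of $m$ consecutive cells, and discard the leftover cells. Shorten each cell by removing a final segment of length $e^{-r'}=\ell e^{-g}$. Both operations remove negligible expected mass.

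A block has length at most $2e^{-r-g}$, so $Y_r$ varies by $O(te^{-g})$ on it. Call a block \emph{good} if $Y_r\ge10g$ at its left endpoint. On the other blocks, $Y_r\le11g$. Started below $11g$, the tilted process stays above $-g$ for a time $n$ with probability $O(g/\sqrt n)$. By Lemma \ref{lem:barrier}, \eqref{eq:low} and the conditional Markov inequality, these blocks have total $W_N$-mass
\begin{equation}\label{eq:bad}
 O_\PP\big(g^3r^{-3/2}n^{-1/2}\big)=O_\PP\Big(\kappa\,\frac{g^3N}{rn}\Big)=o_\PP(\kappa).
\end{equation}
From now on, $j$ runs over the shortened cells in good blocks.

\subsection{Decoupling}
Given the process up to time $r'$, the $U_j$ are independent. Put $x_j=\E_{r'}\Psi_j(U_j)$. Then $|1-x_j|\le1$ and $|x_j|\ll\kappa^{-1}\int_{I_j}W_{r'}$. On a good block, $\int_{I_j}W_r\ll e^{-12g}$. Hence
\[
 \sum_j\E_r|x_j|^2\ll\kappa^{-2}e^{6g}\sum_j\Big(\int_{I_j}W_r\Big)^2\ll\kappa^{-2}e^{-6g}\int W_r .
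\]
It follows that $\prod_j(1-x_j)-\exp(-\sum_jx_j)=O(\sum_j|x_j|^2)$ is negligible.

Given the process up to time $r$, the variables $x_j$ and $x_{j'}$ are independent when $|j-j'|>e^{2g}+1$. The conditional variance of $\sum_jx_j$ is thus $\ll\kappa^{-2}e^{-4g}\int W_r$, which is also negligible. It suffices to prove that
\begin{equation}\label{eq:goal}
 \sum_j\E_r\Psi_j(U_j)=\gamma D/\sqrt\pi+o_\PP(1).
\end{equation}

\subsection{The main term}
If $I_j$ lies in the block with left endpoint $h_0$, then
\[
 U_j=(1+O(te^{-g}))\,\kappa^{-1}e^{-Y_r(h_0)}V_j,\qquad V_j=e^r\int_{I_j}W_N/W_r .
\]
The variable $V_j$ is independent of the process up to time $r$. It has the law of $V$ in Lemma \ref{lem:bias}, with $|I|=e^{-2g}(1-e^{-g})$.

Let $\Gamma(x)=e^{-x}\Psi(e^x)$. This function is Lipschitz, satisfies $0\le\Gamma(x)\ll e^{-|x|}$, and has integral $\gamma$. For $c>0$,
\[
 \E\Psi(cV)=c|I|\,\E\Gamma(\Lambda+\log c).
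\]
Sum over each block and use the hypothesis on the average of the $\Psi_j$. Up to a negligible error, the left side of \eqref{eq:goal} equals
\[
 \kappa^{-1}\int_{\text{good blocks}}\varphi(Y_r)W_r,\qquad\varphi(y)=\E\Gamma(\Lambda-y-\log\kappa).
\]
For $y\le11g$, Lemma \ref{lem:bias} gives $\varphi(y)\ll\PP(\Lambda\le12g)+e^{-g}\ll g/\sqrt n$. By \eqref{eq:low}, extending the integral to $[0,1]$ costs at most the quantity in \eqref{eq:bad}.

We now apply Lemma \ref{lem:lln}. Since $|\log\kappa|\ll\log t$, Lemma \ref{lem:bias} shows that $\varphi/\gamma$ is the density of a variable equal to $M+O(g)$ outside an event of negligible probability. Direct integration gives
\[
 \E\big[Me^{-M^2/(4r)}\big]=\frac{2r\sqrt n}{\sqrt\pi N},\quad \E\big[Me^{-M^2/(16r)}\big]\ll\frac{r\sqrt n}N,\quad \E e^{-M^2/(16r)}\ll\sqrt{\frac rN}.
\]
Moreover, $g\sqrt{r/N}=o(r\sqrt n/N)$, because $rn/N\gg g^{10}$. A shift of $y$ by $O(g)$ changes $y_+e^{-y^2/(4r)}$ by $O(ge^{-y^2/(16r)})$. Consequently
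\[
 \int_0^\infty ye^{-y^2/(4r)}\varphi(y)\dd y\sim\gamma\frac{2r\sqrt n}{\sqrt\pi N},\qquad K_1\ll\frac{r\sqrt n}N,\qquad gK_0=o\Big(\frac{r\sqrt n}N\Big).
\]
Lemma \ref{lem:lln} yields $\int\varphi(Y_r)W_r=(\gamma D+o_\PP(1))\sqrt{n/r}/(\pi N)$. Dividing by $\kappa$ proves \eqref{eq:goal}. \qed

\section{Proof of Proposition \ref{prop:euler}}\label{sec:euler}

Put $v_0=e^{g^3}$, $P_0=e^{v_0}$ and $v_1=\log P$. Then $v_0e^{-r_0}=e^N/v_1=e^{-g}$. We say that a stationary field has spectral density $\varrho$ if its covariance is $\int_0^\infty\cos(v(h-h'))\varrho(v)\dd v$.

\subsection{Gaussian approximation}
Let $G$ be a centered Gaussian field with spectral density $v^{-1}\1_{[v_0,v_1]}(v)$. We first couple $G$ with $(f(p))_{P_0<p\le P}$ so that
\begin{equation}\label{eq:couple}
 \big\|\log(w_P/w_{P_0})-(\sqrt2G-\E G^2)\big\|_\infty\quad\text{is negligible.}
\end{equation}
Write $G=\sqrt2\Re\int_{v_0}^{v_1}e^{-ihv}v^{-1/2}\dd\mathcal B(v)$, where $\mathcal B$ is a complex Brownian motion with $\E|\mathcal B(1)|^2=1$. Divide $(v_0,v_1]$ into $O(e^{4t})$ intervals $J$ of length $\asymp e^{-3t}$. We compare
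\[
 \sum_{\log p\in J}f(p)p^{-1/2}\qquad\text{and}\qquad\int_Jv^{-1/2}\dd\mathcal B(v).
\]
Both are rotation invariant. By the prime number theorem, their variances differ by $O(e^{-c\sqrt{v_0}})$. Mollify a $1$-Lipschitz test function at scale $\varepsilon$ and apply Lindeberg's replacement argument. This bounds the Wasserstein distance from the first variable to a Gaussian of the same variance by $O(\varepsilon+\varepsilon^{-2}P_0^{-1/2})$. So the two variables can be coupled with $L^1$ error $O(e^{-c'\sqrt{v_0}})$. Do this independently for each $J$. The sum of the errors is negligible.

Next, freeze $e^{-ihv}$ at the left endpoint of each $J$, both in the integral and in the sum over primes. Each resulting error has expected squared $H^1([0,1])$ norm $\ll t(e^{-3t}v_1)^2$, and so has negligible supremum. The same argument handles the prime squares in $\log(F_P/F_{P_0})$, since $\sum_{p>P_0}(\log p)^2p^{-2}$ is negligible. Higher prime powers are bounded absolutely. Finally, $\log(\Pi_P/\Pi_{P_0})=\E G^2+O(1/v_0)$ by Mertens' theorem. This proves \eqref{eq:couple}.

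\subsection{Passing to finite range}
Write $k(x)=\int_0^\infty\cos(vx)\hat k(v)\dd v$, where $\hat k\ge0$, and put $\vartheta(v)=\int_v^\infty\hat k$. Then $1-\vartheta(v)\ll v$, and $\vartheta$ decays rapidly. The field $X_N-X_{r_0}$ has spectral density
\[
 \varrho(v)=\big(\vartheta(ve^{-N})-\vartheta(ve^{-r_0})\big)/v .
\]
Take four independent centered Gaussian fields, independent of $(f(p))_{p\le P_0}$. The fields $G^{\rm low}$, $G^{\rm mid}$ and $G^{\rm high}$ have spectral densities
\[
 \vartheta(ve^{-r_0})/v,\qquad\varrho(v),\qquad(1-\vartheta(ve^{-N}))/v,
\]
each restricted to $[v_0,v_1]$. The field $G^{\rm err}$ has spectral density $\varrho$ restricted to the complement of $[v_0,v_1]$. By sampling from conditional laws, we may arrange that
\[
 X_N-X_{r_0}=G^{\rm mid}+G^{\rm err},\qquad G=G^{\rm low}+G^{\rm mid}+G^{\rm high},
\]
and that \eqref{eq:couple} holds. Define
\[
 W_{r_0}=w_{P_0}\,e^{\sqrt2G^{\rm low}-\E(G^{\rm low})^2},\qquad\Xi=e^{\sqrt2G^{\rm high}-\E(G^{\rm high})^2}.
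\]
Then $W_{r_0}$, $X$ and $\Xi$ are independent.

We check \eqref{eq:H}. Clearly $\E W_{r_0}(h)=1$. By \eqref{eq:SW} and the conditional Markov inequality, $\int W_{r_0}=O_\PP(g^{-3/2})$. By Hoeffding's inequality, $(\log W_{r_0})'$ is subgaussian with parameter $O(e^{r_0})$, and its increments are subgaussian with parameter $O(e^{2r_0}|h-h'|)$. Dudley's bound gives $\E\|(\log W_{r_0})'\|_\infty\ll e^{r_0}\sqrt{r_0}=o(te^{r_0})$.

The field $G^{\rm err}$ has variance $O(e^{-g})$, and its derivative has variance $O(e^{2t})$. Thus $\E\|G^{\rm err}\|_\infty\ll e^{-g/2}\sqrt t$, and $\|w_P/(W_N\Xi)-1\|_\infty$ is negligible.

\subsection{Removing the highest frequencies}
The field $G^{\rm high}$ has variance at most $g+O(1)$ and spectral density $O(e^{-N})$. Expanding the exponential in the covariance of $\Xi$, we see that $\Xi$ has spectral density $O(e^{2g-N})$. For deterministic $u$, Plancherel's theorem gives
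\[
 \E\|u(\Xi-1)\|_\ba^2\ll e^{2g-N}\int|u|^2 .
\]
Apply this conditionally on $W$, with $u=W_N\1\{Y_N>3g\}$. The right side is at most $e^{-g}\int W_N$, which is negligible. By \eqref{eq:low} and the conditional Markov inequality, for fixed $C$,
\begin{equation}\label{eq:lowXi}
 \int\1\{Y_N\le Cg\}W_N(1+\Xi)=(1+D)o_\PP(\beta).
\end{equation}
Hence $\|w_P-W_N\|_\ba=(1+D)o_\PP(\beta)$.

With \eqref{eq:mass}, this gives $\sqrt t\int w_P=D/\sqrt\pi+(1+D)o_\PP(1)$. By \eqref{eq:SW}, $D$ is tight and $D/\sqrt\pi\to\M$ in law. We may therefore drop the factors $1+D$.

It remains to prove \eqref{eq:high}. With probability tending to one, $w_P>e^{t-Cg}$ implies that $Y_N\le(C+4)g$ or $\Xi>e^{3g}$. The first case is covered by \eqref{eq:lowXi}. The second is negligible, since $\E[\Xi\1\{\Xi>e^{3g}\}]\le e^{-3g}\E\Xi^2\ll e^{-g}$. \qed

\section{Proof of Proposition \ref{prop:arith}}\label{sec:arith}

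\subsection{Initial reductions}
Let $\eta=t^{-10}$ and $\tau'=\tau+T^{1-\eta}\omega$, where $\omega$ is independent of $\tau$ and has characteristic function $(1-|x|)_+$. The laws of $\tau$ and $\tau'$ are at total variation distance $o(1)$. Let $\QQ$ be the law of $f(n)=n^{-i\tau'}$, and write $\E_\PP$ for the Steinhaus expectation. Convergence in law or in probability under $\QQ$ implies the same for $f(n)=n^{-i\tau}$.

A \emph{polynomial of height $y$} is a linear combination of the functions $f(a)\overline{f(b)}$ with $a,b\le y$. Heights multiply under products. Since $|\log(a/b)|\ge1/\max(a,b)$ for $a\ne b$,
\begin{equation}\label{eq:orth}
 \E_\QQ A=\E_\PP A\quad\text{for every polynomial $A$ of height $T^{1-\eta}$.}
\end{equation}
Call a polynomial \emph{short} if it involves only primes $p\le P$ and has height $P^{t^{O(1)}}$. This height is $T^{o(\eta)}$.

Write $\Pi=\Pi_P$, and let $\Theta$ be the standard normal distribution function. Define the short polynomial
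\[
 \LL(h)=2\Re\sum_{p\le P}\sum_{1\le j\le t^2}\frac{f(p)^j}{jp^{j(1/2+ih)}}-\log\Pi=\log w_P(h)+O(e^{-t^2/3}),
\]
and put
\[
 H(x)=e^x\Theta(10t-x),\qquad\bar w=H(\LL),\qquad\chi=\Theta(t-10g-\LL),\qquad B=\int(1-\chi)\bar w .
\]
Since $\Theta(x)\ll e^x$, we have
\begin{equation}\label{eq:sup}
 \bar w\ll e^{10t},\qquad\chi\bar w\ll e^{t-10g},\qquad 0\le e^{\LL}-\bar w\ll e^{2\LL-10t}.
\end{equation}
Now $\E_\PP w_P^4\ll e^{12t}$, so $\|\bar w(h)-w_P(h)\|_{L^2(\PP)}\ll e^{-t}$. This proves part (1). Also $1-\chi\le\1\{\LL>t-11g\}+e^{-g}$, so \eqref{eq:high} gives
\begin{equation}\label{eq:B}
 B/\beta\to0\quad\text{in probability for Steinhaus $f$.}
\end{equation}

\begin{lemma}\label{lem:local}
Fix an even integer $q$, and let $1\le u\le t^{O(1)}$. Each of $\bar w(h)$ and $\chi(h)$ is within $e^{-u}$, in both $L^q(\PP)$ and $L^q(\QQ)$, of a polynomial in $\LL(h)$ of degree $t^{O(1)}$. The polynomial does not depend on $h$.
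\end{lemma}
\begin{proof}
The function $H$ is the convolution of $e^{x-1/2}\1\{x\le10t+1\}$ with the standard Gaussian density. Smoothly truncate the Fourier transform of that density between frequencies $V$ and $2V$, where $V=u+11t$. This changes $H$ uniformly by $O(e^{10t-V})$. By Bernstein's inequality, the $d$-th derivative of the new function is $O(e^{10t}(2V)^d)$. Its Taylor polynomial of degree $d-1$ at $0$ therefore has error $O(e^{10t}(2V|x|)^d/d!)$.

Take $d=\lceil(Vt)^3\rceil$. Hoeffding's inequality gives $\|\LL(h)\|_{L^{qd}(\PP)}\ll_q t\sqrt d$. By \eqref{eq:orth}, the same bound holds under $\QQ$. The Taylor error thus has $L^q$ norm $\ll e^{10t}(C_qVt/\sqrt d)^d=o(e^{-u})$. The proof for $\chi$ is the same, since $\Theta$ is the Gaussian convolution of an indicator.
\end{proof}

We record a consequence. Let $A$ be a product of boundedly many factors of the form $\bar w(h_i)$ or $\chi(h_i)$. Let $A'$ be a polynomial of height $T^{1/2-\eta}$ with $\|A'\|_{L^2(\PP)}\le\exp(t^{O(1)})$. Then
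\begin{equation}\label{eq:transfer}
 \E_\QQ[AA']=\E_\PP[AA']+O(e^{-t^2}).
\end{equation}
Indeed, $A'$ has the same $L^2$ norm under both laws. By Lemma \ref{lem:local} with $u$ large, \eqref{eq:sup} and H\"older's inequality, we may replace $A$ by a short polynomial. Then \eqref{eq:orth} applies.

\subsection{Transfer of limit laws}

\begin{lemma}\label{lem:res}
Let $\mathcal F$ be a polynomial statistic of degree at most $K$, and let $0\le\lambda\le t^{O(1)}$. Put
\[
 \Delta=1+t^{-1}\Big(\int\bar w\Big)^K+\lambda B+i\mathcal F(\bar w).
\]
There is a short polynomial $Q$ with $\|Q\|_{L^4(\PP)}\le\exp(t^{O(1)})$ such that $\|Q-1/\Delta\|_{L^2}\ll e^{-t^2/3}$ under both $\PP$ and $\QQ$. In particular, $\E_\QQ\Delta^{-1}=\E_\PP\Delta^{-1}+o(1)$.
\end{lemma}
\begin{proof}
\emph{Analyticity.} For real $x$ and complex $|z|\le1/t$, we claim that
\begin{equation}\label{eq:Hz}
 |H(x+z)-H(x)|\ll t|z|\,(1+H(x)).
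\end{equation}
If $x\le11t$, the Mills ratio bound gives $|\Theta'(10t-x-z)|\ll t\,\Theta(10t-x)$, and so $|H'(x+z)|\ll tH(x)$. If $x>11t$, Gaussian decay gives $|H'(x+z)|\ll1$. This proves \eqref{eq:Hz}. The increments of $H(x)\Theta(x-t+10g)$ obey the same bound, because $\Theta$ and $\Theta'$ are bounded on a horizontal strip.

Regard $\Delta$ as an entire functional of $\LL\in C([0,1];\mathbb C)$. For real $\LL$ and complex $v$ with $\|v\|_\infty\le\delta\le1/t$, we obtain
\[
 |\Delta(\LL+v)-\Delta(\LL)|\le t^{O(1)}\delta\Big(1+\int\bar w\Big)^K .
\]
Choose $\delta=t^{-C}$, with $C$ so large that this is at most $\frac12\Re\Delta(\LL)$. Then $1/\Delta$ is holomorphic and bounded by $2$ on the ball of radius $\delta$ around each real $\LL$. By Cauchy's estimates, its $l$-th differential at real points has norm at most $2(l/\delta)^l$.

\emph{Approximation under $\PP$.} Write $f(p)=e^{i\theta_p}$, and view $\Phi=1/\Delta$ as a function of $(\theta_p)_{p\le P}$. We have $\|\partial_{\theta_p}^l\LL\|_\infty\le(Cl)^lp^{-1/2}$. Mixed derivatives of $\LL$ in distinct primes vanish.

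Let $m=\lceil t^2\rceil$. The chain rule expresses $\partial_{\theta_{p_1}}\cdots\partial_{\theta_{p_m}}\Phi$ as a sum over the at most $m^m$ partitions of $\{1,\dots,m\}$. A term vanishes unless $p_i$ is constant on each block $b$. If it is, with value $p_b$, the term is at most $2(m/\delta)^m(Cm)^m\prod_bp_b^{-1/2}$ in modulus. Since $\sum_{p\le P}1/p\le t$, Parseval's identity and Minkowski's inequality give
\[
 \sum_\nu|\nu|^{2m}|\hat\Phi(\nu)|^2=\sum_{p_1,\dots,p_m\le P}\E_\PP|\partial_{\theta_{p_1}}\cdots\partial_{\theta_{p_m}}\Phi|^2\le4\big(Cm^3\sqrt t/\delta\big)^{2m}.
\]
Here $\nu=(\nu_p)$ runs over integer vectors, and $|\nu|$ is the Euclidean norm.

Let $Q$ be the Fourier projection of $\Phi$ onto $|\nu|\le d:=eCm^3\sqrt t/\delta$. Then $\|Q-\Phi\|_{L^2(\PP)}\le2e^{-t^2}$. The polynomial $Q$ is short, since $\sum_p|\nu_p|\le d^2$ on its spectrum.

By \cite{Weissler}, the multiplier $e^{in\theta}\mapsto3^{-n^2/2}e^{in\theta}$ is a contraction from $L^2$ to $L^4$ of the circle. This tensorizes, and gives $\|Q\|_{L^4(\PP)}\le3^{d^2/2}$.

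\emph{Approximation under $\QQ$.} By \eqref{eq:sup}, $|\Delta|\le e^{O(t)}$. Hence $\E_\PP|Q\Delta-1|^2\ll e^{-t^2}$. Expand $|Q\Delta-1|^2$, and apply \eqref{eq:transfer} inside the integrals, with $A'\in\{|Q|^2,Q,\overline Q\}$. This gives $\E_\QQ|Q\Delta-1|^2\ll t^{O(1)}e^{-t^2}$. As $|\Delta|\ge1$, the bound under $\QQ$ follows. The last assertion holds because $\E_\QQ Q=\E_\PP Q$.
\end{proof}

To prove part (2), note that $\E\int\bar w\ll1$ under both laws, by \eqref{eq:transfer}. So $t^{-1}(\int\bar w)^K\to0$ in probability under both. Lemma \ref{lem:res} with $\lambda=0$ now shows that, for every real $s$,
\[
 \E_\QQ\frac1{1+is\mathcal F(\bar w)}-\E_\PP\frac1{1+is\mathcal F(\bar w)}\longrightarrow0 .
\]
Thus the Stieltjes transform of $\mathcal F(\bar w)$ under $\QQ$ converges, on the positive imaginary axis, to that of the Steinhaus limit law. This implies convergence in law.

\subsection{The large primes}
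It remains to prove part (3). Define
\[
 S(h)=\sum_{\substack{a\le T^\eta\\p\mid a\Rightarrow p\le P}}\frac{f(a)}{a^{1/2+ih}},\qquad
 R(h)=\sum_{\substack{b\le T^{1/2-3\eta}\\p\mid b\Rightarrow p>P}}\frac{f(b)}{b^{1/2+ih}},
\]
and put $\tilde w=|S|^2/\Pi$ and $\rho=\E_\PP|R|^2$. Let $d(a)$ be the divisor function. Rankin's trick with exponent $1/\log P$ gives
\begin{equation}\label{eq:rankin}
 \sum_{\substack{a>T^\eta\\p\mid a\Rightarrow p\le P}}\frac{d(a)}a\ll\exp\big(-\eta e^g+O(t)\big)\ll e^{-t^2}.
\end{equation}
The elementary inequality $\E_\PP|\sum c_af(a)|^4\le(\sum|c_a|^2d(a))^2$ then gives $\|S-F_P\|_{L^4(\PP)}\ll e^{-t^2/2}$. Hence
\begin{equation}\label{eq:ww}
 \|\tilde w(h)-\bar w(h)\|_{L^2}\ll e^{-t}
\end{equation}
under $\PP$. By \eqref{eq:transfer}, it holds under $\QQ$ as well.

The product $SR$ is the sum of $f(n)n^{-1/2-ih}$ over a set $\mathcal N\subset[1,T^{1/2-2\eta}]$. By \eqref{eq:rankin}, the integers $n\le\sqrt T$ outside $\mathcal N$ satisfy $\sum1/n\ll\eta\log T$. It follows that
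\[
 2\rho\Pi=(1+O(\eta))\log T,\qquad\rho\asymp e^g .
\]

The approximate functional equation \cite[Chapter IV]{Titchmarsh} states that
\[
 \zeta(\tfrac12+iv)=\Sigma(v)+e^{-2i\theta(v)}\overline{\Sigma(v)}+O(v^{-1/4}),\qquad\Sigma(v)=\sum_{n\le\sqrt{v/2\pi}}n^{-1/2-iv},
\]
where $\theta$ is real and $2\theta'(v)=\log(v/2\pi)+O(1/v)$. Take $f(n)=n^{-i\tau}$. Expanding the square gives $\E|\Sigma(\tau+h)-S(h)R(h)|^2\ll\eta\log T$; the off-diagonal terms contribute $O(T^{-1/2}\log T)$. Similarly, $\E|SR|^2\ll\log T$. By Cauchy--Schwarz,
\begin{equation}\label{eq:afe}
 Z_T=\tilde w\frac{|R|^2}\rho+\Re\Big(e^{2i\theta(\tau)}\Big(\frac\tau{2\pi}\Big)^{ih}\frac{S^2R^2}{\rho\Pi}\Big)+\mathrm{Err},\qquad\E\int|\mathrm{Err}|\ll t^{-5}.
\end{equation}
We split both main terms according to $1=(1-\chi)+\chi$.

We need two estimates for $R$ under the Steinhaus law. The first is $\E_\PP|R|^4\le\rho^4$. The second is that, for $a\in L^2([0,1])$,
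\begin{equation}\label{eq:var}
 \E_\PP\Big|\int a\,(|R|^2-\rho)\Big|^2+\E_\PP\Big|\int a\,(R^2-1)\Big|^2\ll\frac{\rho^3}{\log P}\int|a|^2 .
\end{equation}
Every solution of $b_1b_2=b_3b_4$ can be written as $(n_1n_2,\,n_3n_4,\,n_1n_3,\,n_2n_4)$, with each $n_i$ in the range of summation of $R$. This gives the first estimate. With $\hat a(x)=\int a(h)e^{-ixh}\dd h$, it also bounds the left side of \eqref{eq:var} by
\[
 \sum_{\substack{n_1,\dots,n_4\\ n_2\ne n_3}}\frac{|\hat a(\log(n_2/n_3))|^2}{n_1n_2n_3n_4}+\sum_{n_1n_2n_3n_4>1}\frac{|\hat a(\log(n_1n_2n_3n_4))|^2}{n_1n_2n_3n_4}.
\]
In every term, some variable $n$ in the argument of $\hat a$ exceeds $1$, and hence exceeds $P$. For $y\ge P$, the upper bound sieve shows that $O(y/\log P)$ integers up to $y$ have no prime factor $\le P$. The sum over $n$ is therefore
\[
 \ll\frac1{\log P}\sum_{l\in\mathbb Z}\sup_{[l,l+1]}|\hat a|^2\ll\frac{\|\hat a\|_2^2+\|\hat a'\|_2^2}{\log P}\ll\frac1{\log P}\int|a|^2 .
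\]
The other three variables contribute at most $\rho^3$. This proves \eqref{eq:var}.

\subsection{Contribution of the high points}
The parts of \eqref{eq:afe} weighted by $1-\chi$ each have $L^1([0,1])$ norm at most $\int(1-\chi)\tilde w|R|^2/\rho$. By \eqref{eq:ww} and the bound $\E_\QQ|R|^4\le\rho^4$, this differs negligibly from
\[
 B'=\int(1-\chi)\bar w|R|^2/\rho .
\]
Apply Lemma \ref{lem:res} with $\mathcal F=0$, $K=1$ and $\lambda=1/\beta$. By \eqref{eq:B}, $\E_\PP\Delta^{-1}\to1$, and so $\E_\QQ\Delta^{-1}\to1$. Since $\Delta\ge1$, it follows that $\Delta\to1$ in $\QQ$-probability. Hence $B/\beta\to0$ and $Q\to1$ in $\QQ$-probability.

Under $\PP$, the sum $R$ is independent of $(f(p))_{p\le P}$. Apply \eqref{eq:transfer} with $A'=|QR|^2/\rho$, and use $B\ll e^{10t}$. This gives
\[
 \E_\QQ\big[|Q|^2B'\big]=\E_\PP\big[|Q|^2B\big]+O(e^{-t^2})\le2\,\E_\PP\big[B/\Delta^2\big]+O(e^{-t}).
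\]
Now $B/\Delta^2\le\beta\min(1,B/\beta)$, so the right side is $o(\beta)$ by \eqref{eq:B}. Therefore $B'/\beta\to0$ in $\QQ$-probability.

\subsection{Contribution of the remaining points}
We claim that
\begin{equation}\label{eq:good}
 \E_\QQ\Big\|\chi\tilde w\Big(\frac{|R|^2}\rho-1\Big)\Big\|_\ba+\E_\QQ\Big\|\frac{\chi S^2R^2}{\rho\Pi}\Big\|_\ba\ll e^{-g},
\end{equation}
uniformly over admissible $\ba$.

Replacing $R^2$ by $R^2-1$ costs at most $\E_\QQ\int\tilde w/\rho\ll e^{-g}$. Next, replace $\chi$ by the short polynomial $\tilde\chi$ from Lemma \ref{lem:local}, with $q=4$ and $u=t^2$. By Cauchy--Schwarz and \eqref{eq:orth}, this costs $e^{-t^2+O(t)}$.

The squares of the two seminorms are now polynomials of height $T^{1-\eta}$, so we may compute their means under $\PP$. Condition on $(f(p))_{p\le P}$, apply \eqref{eq:var} for each $j$, and use $\sum_j|a_j|^2\le1$. By \eqref{eq:ww} and \eqref{eq:sup}, these means are
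\[
 \ll\frac\rho{\log P}\,\E_\PP\int|\tilde\chi\tilde w|^2\ll e^{2g-t}\Big(1+\E_\PP\int(\chi\bar w)^2\Big)\ll e^{-8g}.
\]
This proves \eqref{eq:good}.

Finally, we treat the phase in \eqref{eq:afe}. Write
\[
 \Big(\frac\tau{2\pi}\Big)^{ih}=\sum_{l\ge0}\frac{(i\log(\tau/T))^l}{l!}\,h^l\Big(\frac T{2\pi}\Big)^{ih},\qquad|\log(\tau/T)|\le1 .
\]
Multiplying $\ba$ or its complex conjugate by $h^l(T/2\pi)^{ih}$ gives an admissible family. Summing \eqref{eq:good} over these families, with weights $1/l!$, shows that $\chi$ times the second term of \eqref{eq:afe} has negligible seminorm.

By \eqref{eq:good} and \eqref{eq:ww}, $\chi$ times the first term differs negligibly from $\chi\bar w$ in this seminorm. Altogether,
\[
 \|Z_T-\bar w\|_\ba\le B+2B'+O_\PP(t^{-5})=o_\PP(\beta).
\]
This proves part (3), and completes the proofs of Theorems \ref{thm:cauchy} and \ref{thm:max}. \qed

\end{document}
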